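\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Hor}{\mathcal{H}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
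\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\title[Homogeneity of manifold submetries]{Homogeneity of manifold submetries from symmetric spaces of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a singular Riemannian foliation with closed leaves of dimension at most $k$, on an irreducible compact symmetric space of rank $r>2\sqrt{k}+9$, is given by the orbits of a compact group of isometries. The same holds for manifold submetries with connected fibers. The quadratic relation between $k$ and $r$ is optimal up to a constant factor. If the space $M$ is not a Grassmannian, it is enough that $k\leq(\frac12-\frac{10}{r})\dim M$.

An intermediate result, valid in every rank, is that the values of a basic normal vector field along a generic connected fiber are congruent to each other under isometries of $M$.
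\end{abstract}

\maketitle

\section{Introduction}

A \emph{manifold submetry} $\sigma\colon M\to Q$ is a map from a Riemannian manifold to a metric space which sends each ball onto a ball of the same radius, and whose fibers are smooth submanifolds. Singular Riemannian foliations with closed leaves are the main examples. We call $\sigma$ \emph{homogeneous} when its fibers are the orbits of a group of isometries of $M$.

Lin, Mendes and Radeschi \cite{LMR25} proved that manifold submetries from compact normal homogeneous spaces, in particular from compact symmetric spaces, are algebraic. They correspond to algebras of functions preserved by the Laplacian, and these algebras behave like rings of invariants. The present article addresses the question behind this analogy: when is there actually a group?

In rank one there often is none. Spheres carry inhomogeneous isoparametric hypersurfaces \cite{FKM81} and Clifford foliations \cite{Rad14}. Homogeneity is known there for leaves of dimension at most three \cite{GG88,Rad12}, and regular foliations are classified \cite{LW16}.

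In higher rank, the published homogeneity theorems that we know assume special geometry. Following Thorbergsson's theorem on isoparametric submanifolds \cite{Tho91}, Christ \cite{Chr02} and Lytchak \cite{Lyt14} treated \emph{polar} foliations. On compact Lie groups, motivated by \cite[Problem 5.4]{Gro02}, Munteanu \cite{Mun06} treated regular foliations with one-dimensional leaves, and Speran\c{c}a \cite{Spe17} those with totally geodesic leaves. Kerin and Shankar \cite{KS12} found Riemannian submersions from simple groups which are not biquotient projections.

Our main result allows singular fibers, and assumes only a bound on their dimension. Symmetric spaces are connected, and compact simple Lie groups are counted among the irreducible ones.

\begin{maintheorem}\label{main}
Let $M$ be an irreducible symmetric space of compact type and rank $r$. Let $\sigma\colon M\to Q$ be a manifold submetry with connected fibers, and let $k$ be the largest dimension of a fiber. Assume one of the following:
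\begin{enumerate}[(a)]
\item $r>2\sqrt{k}+9$.
\item $M$ is not locally a real, complex or quaternionic Grassmannian, and $k\leq\left(\frac12-\frac{10}{r}\right)\dim M$.
\end{enumerate}
Then the fibers of $\sigma$ are the orbits of a compact connected $k$-dimensional group of isometries of $M$.
\end{maintheorem}

For arbitrarily large $r$ there are inhomogeneous examples with $k<2r^2+r$ (Example \ref{sharp}). So the order of growth in (a) cannot be improved. Part (b) covers, asymptotically, half of all possible fiber dimensions. The theorem says nothing in rank at most nine, and we do not claim that its constants are optimal.

Algebraicity enters the proof through the following statement, which has no restriction on rank or dimension.

\begin{maintheorem}\label{congruent}
Let $M$ be an irreducible symmetric space of compact type, $G$ the identity component of its isometry group, and $\sigma\colon M\to Q$ a manifold submetry. There is an open dense saturated set $M_0\subset M$ with the following property. If $L$ is a connected component of a fiber in $M_0$, then all values of a basic normal vector field along $L$ lie in one $G$-orbit in $TM$.
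\end{maintheorem}

It is asked in \cite{LW24} whether the fibers of a manifold submetry, if connected, form a smooth singular foliation. It is asked in \cite{LMR25} whether its algebra of basic algebraic functions is finitely generated, and which of these algebras give regular foliations. In the range of Theorem \ref{main} we obtain:

\begin{maincorollary}\label{cor}
Under the hypotheses of Theorem \ref{main}, the fibers of $\sigma$ form a singular Riemannian foliation. The basic algebraic functions are the invariants of a compact connected group of isometries, and form a finitely generated algebra. The foliation is regular if and only if this group acts with finite isotropy groups.
\end{maincorollary}

\subsection*{Open questions}

\begin{question}
Is there a constant $C$ such that a manifold submetry with connected fibers from a compact simple Lie group of rank $r$ is homogeneous whenever $\dim Q>Cr$?
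\end{question}
The bases in \cite{KS12} and in Example \ref{sharp} have dimension $O(r)$. The criterion in Proposition \ref{killing} does not involve $k$, but our way of verifying it stops at half the dimension.

\begin{question}
Does Theorem \ref{main} hold for singular Riemannian foliations with non-closed leaves?
\end{question}

\subsection*{Overview of the proofs}\

{\bf Theorem \ref{congruent}:} Along a horizontal geodesic, the basic eigenfunctions are trigonometric polynomials. Their frequencies confine the eigenvalues of the Jacobi operator to a countable set, so these eigenvalues are constant along $L$. It follows that a horizontal vector $X$ stays horizontal, to first order, when it is moved in any direction that commutes with $X$.

{\bf Theorem \ref{main}:} We regard tangent vectors as matrices. For a generic subspace $D$, let $N(D)$ be the common kernel of the horizontal vectors that vanish on $D$. Integrability of the vertical distribution shows that, once $N(D)/D$ is nonzero, it must grow whenever $D$ does. This forces the fibers to be large. Hence $N(D)=D$ for small $D$. In that case every vertical vector determines a Killing field which is vertical to first order, and a curvature computation shows that this field is vertical everywhere.

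Several of the tools are borrowed. Commuting pairs of vectors were used for submersions from Lie groups in \cite{Mun06,Tap09}. Differentiating a linear relation at a generic point is a standard device for spaces of matrices of bounded rank, see \cite{dSP15}. Proposition \ref{inner} is in the spirit of the theorem that local derivations of semisimple Lie algebras are inner \cite{AK16}. The connection describing Killing fields is Kostant's \cite{Kos55}. The uniform description of the classical symmetric spaces is the familiar ``tenfold way'' \cite{AZ97}.

\section{Preliminaries}

\subsection{Manifold submetries}\label{prelimsub}
A function is \emph{basic} if it is constant on the fibers of $\sigma$. It is \emph{algebraic} if it is a finite sum of Laplace eigenfunctions. We use the following part of \cite[Theorem A]{LMR25}.

\begin{theorem}\label{LMR}
Let $\sigma\colon M\to Q$ be a manifold submetry from a compact normal homogeneous space. The basic algebraic functions form an algebra preserved by the Laplacian. There are finitely many basic eigenfunctions $\rho_i$ such that the fibers of $\sigma$ are the level sets of $\rho=(\rho_i)$.
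\end{theorem}

The $\rho_i$ are real analytic. The functions $\ip{\nabla\rho_i}{\nabla\rho_j}$ are basic, since they can be expressed through products and the Laplacian. Thus the set $M_0$ where $d\rho$ has maximal rank is open, dense and saturated, and on it $\rho$ is locally a Riemannian submersion. The fibers of maximal dimension $k$ also fill an open dense set \cite[Section 2]{LMR25}, so the fibers in $M_0$ have dimension $k$.

Let $\V$ and $\Hor$ be the vertical and horizontal bundles over $M_0$. The basic normal fields along a fiber in $M_0$ are the gradients of the linear combinations of the $\rho_i$. For $Y\in T_pM$, $\xi\in\V_p$ and $X\in\Hor_p$, put
\[b(Y,\xi,X)=\ip{\nabla_Y\tilde\xi}{X}=-\ip{\xi}{\nabla_Y\tilde X},\]
where $\tilde\xi,\tilde X$ are any extensions to sections of $\V,\Hor$. Since $\V$ is integrable,
\begin{equation}\label{integrable}
b(\xi,\xi',X)=b(\xi',\xi,X)\qquad\text{for }\xi,\xi'\in\V_p .
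\end{equation}

\subsection{Classical symmetric spaces}\label{prelimsym}
An irreducible symmetric space of compact type and rank $r>8$ is locally one of the spaces in the table below \cite[Chapter X]{Hel78}. In each case $n\geq r$. \emph{We assume $n\geq10$.}

Each row lists a Euclidean space $W$ and generators of a finite group $\Gamma\subset O(W)$. Let $\chi\colon\Gamma\to\{\pm1\}$ be the character equal to $1$ on the even generators and to $-1$ on the odd one. Let $\A\subset\operatorname{End}_\RR(W)$ be the span of $\Gamma$.

\begin{center}\small
\begin{tabular}{l|l|l|l|l|l}
$M$ & $W$ & even & odd & $\A$ & $\delta$\\ \hline
$SO(n),SU(n),Sp(n)$ & $\FF^n\oplus\FF^n$ & units, $s$ & $t$ & $M_2(\FF)$ & $\kappa-1$\\
$SU(n)/SO(n)$ & $\CC^n$ & $i$ & conjugation & $M_2(\RR)$ & $1$\\
$SU(2n)/Sp(n)$ & $\HH^n$ & $R_i$ & $R_j$ & $\HH$ & $1$\\
$SO(2n)/U(n)$ & $\CC^n$ & $-1$ & $i$ & $\CC$ & $0$\\
$Sp(n)/U(n)$ & $\HH^n$ & $R_i,R_j$ & $L_i$ & $M_2(\CC)$ & $2$\\
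$\operatorname{Gr}_n(\FF^{n+q})$, $q\geq n$ & $\FF^n\oplus\FF^q$ & units & $s$ & $\FF\oplus\FF$ & $\kappa$
\end{tabular}
\end{center}

Here $s(x,y)=(x,-y)$ and $t(x,y)=(y,x)$, while $L$ and $R$ denote left and right multiplication. The ``units'' are the right multiplications by $-1$ and by the standard imaginary units of $\FF$. In every row, $\FF\in\{\RR,\CC,\HH\}$ denotes the division algebra appearing in $\A$, and $\kappa=\dim_\RR\FF$.

The map $\gamma\mapsto\chi(\gamma)\gamma$ extends to an automorphism $\alpha\mapsto\alpha^\chi$ of $\A$. In the last row it exchanges the two factors. So in all cases \emph{$\A$ has no proper nonzero ideal invariant under this automorphism}. Set
\begin{align*}
\kk&=\{Z\in\mathfrak{so}(W): Z\gamma=\gamma Z\ \text{for all }\gamma\in\Gamma\},\\
\p&=\{X\in\mathfrak{so}(W): X\gamma=\chi(\gamma)\gamma X\ \text{for all }\gamma\in\Gamma\},
\end{align*}
with the inner product $\ip XY=\frac12\tr(X^TY)$. Up to scale, $\kk\oplus\p$ is the symmetric pair of $M$, except that for $SU(n)$, $SU(n)/SO(n)$ and $SU(2n)/Sp(n)$ it is that of $M\times\RR$. In these three cases, the local arguments of Sections \ref{S:kernels} and \ref{S:killing} take place on $M\times\RR$, with the extra direction declared horizontal.

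Locally, $W$ defines a homogeneous vector bundle, also denoted by $W$. For its canonical connection $\nabla$, the metric, the action of $\Gamma$, and the action of the tangent bundle $\p$ on $W$ are parallel. The curvature is $R(Y,Y')=-[Y,Y']$.

An $\A$-submodule of $W$ amounts to a subspace of $\FF^n$ or, for Grassmannians, to a pair of subspaces of $\FF^n$ and $\FF^q$. We call these subspaces its \emph{components}. The \emph{length} $\ell$ of a submodule is the sum of the $\FF$-dimensions of its components. A submodule has \emph{type} $d$ if each component has dimension $d$.

``Generic'' will mean outside a proper real algebraic subset. For $j\leq5$, a generic $j$-tuple of vectors freely generates a submodule, which is a generic one of type $j$ or $2j$.

Kernels and images of elements of $\p$ are submodules. For a submodule $D$, put
\[\p_D=\{X\in\p: XD=0\},\qquad \rr_D=\p\cap\p_D^\perp=\{\zeta\in\p:\zeta(D^\perp)\subset D\}.\]
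If the components of $D^\perp$ have dimension $m$, respectively $(m_1,m_2)$, then
\begin{equation}\label{dimp}
\dim\p_D=\kappa\binom m2+\delta m,\qquad\text{respectively}\qquad\dim\p_D=\kappa m_1m_2 .
\end{equation}
In both cases, if $S$ has type one and $S\cap D=0$, then
\begin{equation}\label{step}
\dim\p_D-\dim\p_{D+S}=\kappa\,\ell\big(W/(D+S)\big)+\delta .
\end{equation}

\subsection{Linear algebra}
For $u,v,x\in W$, define $u\wedge v\in\p$ and $\lambda(u,x)\in\A$ by
\[u\wedge v=\frac1{|\Gamma|}\sum_{\gamma}\chi(\gamma)\,\gamma(uv^T-vu^T)\gamma^{-1},\qquad
\lambda(u,x)=\frac1{|\Gamma|}\sum_\gamma\chi(\gamma)\ip{\gamma u}{x}\gamma .\]
For $X\in\p$ and $\gamma\in\Gamma$ we have
\begin{gather*}
\ip{u\wedge v}{X}=\ip{Xv}{u},\qquad \gamma u\wedge\gamma v=\chi(\gamma)\,u\wedge v,\\
(u\wedge v)x=\lambda(v,x)u-\lambda(u,x)v .
\end{gather*}
In particular, the $u\wedge v$ span $\p$, and those with $u\in D$ span $\rr_D$. Since $\ip{\lambda(u,x)^\chi u}{x}$ is the average of $\ip{\gamma u}{x}^2$, we have $\lambda(u,x)=0$ if and only if $x\perp\A u$.

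For $P\in\operatorname{End}_\RR(W)$ commuting with $\Gamma$ and $Y\in\p$, write $P*Y=PY+YP^T$. Then
\[P*(u\wedge v)=Pu\wedge v+u\wedge Pv,\]
and $P*Y=[P,Y]$ when $P\in\kk$.

\begin{lemma}\label{linear}
Let $E\subset W$ be a submodule whose components have codimension at least $6$. Let $F\colon\p\to W/E$ be a linear map such that $F(u\wedge v)\in\A u+\A v$ modulo $E$, for generic $(u,v)$. Then there is a unique $c\in W$ with $F(Y)=Yc$ modulo $E$ for all $Y\in\p$.
\end{lemma}
\begin{proof}
Generic triples of vectors are independent over $\A$ in $W/E$. So for generic $(u,v)$ we can write $F(u\wedge v)=\mu(u,v)v-\mu(v,u)u$, with a unique rational $\A$-valued function $\mu$.

Expand $F(u\wedge(v+v'))$ for generic $(u,v,v')$. The coefficients of $v$ and $v'$ show that $\mu(u,v)=\mu(u)$ is independent of $v$. The coefficient of $u$ shows that $\mu(v+v')=\mu(v)+\mu(v')$. Being rational, $\mu$ is therefore linear. From $\gamma u\wedge\gamma v=\chi(\gamma)u\wedge v$ we get
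\[\mu(\gamma u)=\chi(\gamma)\mu(u)\gamma^{-1}.\]

The trace form on $\A$ is nondegenerate. Hence a linear map with this equivariance is determined by the linear form $\tr\mu$, and such maps form a space of dimension at most $\dim W$. The maps $-\lambda(\cdot,c)$ belong to this space and depend injectively on $c$. So $\mu=-\lambda(\cdot,c)$ for a unique $c$, which says that $F(u\wedge v)=(u\wedge v)c$.
\end{proof}

\section{Horizontal vectors and the proof of Theorem \ref{congruent}}

In this section $M$ is any irreducible symmetric space of compact type, with base point $o$ and Cartan decomposition $\kk\oplus\p$ of the Lie algebra of $G$. The metric is a multiple of the Killing form.

\begin{proof}[Proof of Theorem \ref{congruent}]
Let $g\cdot o\in M_0$, and let $X\in\p$ be such that $g_*X$ is horizontal. Put $c(t)=g\exp(tX)\cdot o$. We claim that \emph{the eigenvalues of $i\ad X$ lie in the rational span of the frequencies of the functions $\rho_j\circ c$.}

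Let $T$ be the closure of $\exp(\RR X)$. The Cartan involution inverts $T$, so the Lie algebra of $T$ lies in $\p$. Let $\Lambda$ be the character group of $T$, and define $\omega\colon\Lambda\to\RR$ by $\theta(\exp tX)=e^{i\omega(\theta)t}$. This homomorphism is injective.

Eigenspaces of the Laplacian are finite-dimensional $G$-modules. So each function $h\mapsto\rho_j(gh\cdot o)$ on $T$ is a finite linear combination of characters. Let $\Lambda_0\subset\Lambda$ be the subgroup generated by the characters that occur. Then $\omega(\Lambda_0)$ is generated by the frequencies of the $\rho_j\circ c$. The eigenvalues of $i\ad X$ lie in $\omega(\Lambda)$, so it suffices to show that $\Lambda_0$ has finite index.

Otherwise $\Lambda_0$ is trivial on a circle $\exp(\RR Y)\subset T$, where $Y\neq0$ and $\exp Y=e$. Then $\rho$ is constant on $g\exp(\RR Y)\cdot o$. Hence $g_*Y$ is vertical and $\ip XY=0$. Let $\theta_a$ be the weights of $T$ in the adjoint representation, written additively and with multiplicity, and let $d\theta_a(Y)=2\pi i m_a$ with $m_a\in\mathbb Z$. The character $\theta=\sum m_a\theta_a$ is nontrivial, because $d\theta(Y)=2\pi i\sum m_a^2\neq0$. But $\omega(\theta)$ is a multiple of the Killing product of $X$ and $Y$, so it vanishes. This contradiction proves the claim.

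Now let $\tilde X$ be a basic normal field along $L$. The curves $t\mapsto\rho(\exp_p t\tilde X_p)$, for nearby points $p\in L$, agree for small $t$, because $\rho$ is locally a Riemannian submersion. By analyticity and connectedness they agree for all $t$ and all $p\in L$. By the claim, the eigenvalues of $\ad\tilde X_p$ stay in a fixed countable set. They are continuous in $p$, hence constant.

An element of a maximal abelian subspace of $\p$ is determined by the values of the roots on it. So only finitely many $G$-orbits in $TM$ have a given spectrum. Since $L$ is connected, $\tilde X$ stays in one of them.
\end{proof}

\begin{proposition}\label{commute}
Let $p\in M_0$, $\xi\in\V_p$, $X\in\Hor_p$ and $Y\in T_pM$. If $[X,Y]=0$, then $b(Y,\xi,X)=0$.
\end{proposition}
\begin{proof}
Write $X=\nabla f(p)$, with $f$ a linear combination of the $\rho_i$. The Hessian of $f$ is symmetric, so
\[b(Y,\xi,X)=-\ip{\xi}{\nabla_Y\nabla f}=-\ip{\nabla_\xi\nabla f}{Y}.\]
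Parallel transport is induced by elements of $G$. By Theorem \ref{congruent}, $\nabla_\xi\nabla f$ is therefore tangent to the isotropy orbit of $X$. So it equals $[Z,X]$ for some $Z\in\kk$, and $\ip{[Z,X]}{Y}=\ip{Z}{[X,Y]}=0$.
\end{proof}

Both \eqref{integrable} and Proposition \ref{commute} remain valid on $M\times\RR$, since $b$ vanishes when $X$ or $Y$ is tangent to the factor $\RR$.

\section{Common kernels of horizontal vectors}\label{S:kernels}

From now on $M$ is as in Section \ref{prelimsym}. In this section we show that, if the fibers are small, no nonzero vertical vector lies in $\rr_D$ for a generic submodule $D$ of type $8$.

\begin{definition}
For $p\in M_0$ and a submodule $D\subset W_p$, put
\[\Hor_D=\Hor_p\cap\p_D=(\V_p+\rr_D)^\perp,\qquad N(D)=\bigcap_{X\in\Hor_D}\ker X .\]
\end{definition}
Thus $N(D)$ is a submodule containing $D$, and it increases with $D$.

Work on a small connected open set $\Omega\subset M_0$, over which the bundles are trivialized by an analytic section of the isotropy frame bundle. Call $D\subset W_p$ \emph{good} if $\dim\Hor_D$ is minimal among all pairs $(p,D)$ of the same type and, subject to this, the components of $N(D)$ have minimal dimension.

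By Cramer's rule, these are conditions of maximal rank on matrices that are analytic in $p$ and polynomial in $D$. So goodness is an open condition, and $\Hor_D$ and $N(D)$ vary analytically over good pairs. After shrinking $\Omega$, at every $p\in\Omega$ the generic submodule of each type is good. For good $D$ of type $d$, write
\[h(d)=\dim\Hor_D,\qquad e(d)=\ell\big(N(D)/D\big).\]

\begin{lemma}\label{tangent}
Let $\mathcal W\subset\p$ be a subspace. Let $D$ be a submodule such that $\dim(\mathcal W\cap\rr_{D'})$ is constant for $D'$ near $D$. If $\zeta\in\mathcal W\cap\rr_D$ and $X\in\mathcal W^\perp\cap\p_D$, then $X\zeta=0$.
\end{lemma}
\begin{proof}
Let $Z\in\kk$, and extend $\zeta$ to a smooth curve $\zeta(s)\in\mathcal W\cap\rr_{e^{sZ}D}$. Then $\zeta'(0)\in\mathcal W$ and $\zeta'(0)-[Z,\zeta]\in\rr_D$. Hence $\ip{[Z,\zeta]}{X}=0$. As $Z$ is arbitrary, $\zeta X=X\zeta$. The left side has image in $D$ and the right side has image in $D^\perp$, so both vanish.
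\end{proof}

\begin{lemma}\label{transverse}
If $e(8)=0$, then $\V_p\cap\rr_D=0$ for every good $D$ of type $8$.
\end{lemma}
\begin{proof}
Suppose $0\neq\xi\in\V_p\cap\rr_D$, and let $X\in\Hor_D$. Let $T\colon D\to D^\perp$ be $\A$-linear, and put $Z=T-T^T\in\kk$. Extend $\xi$ to a curve $\xi(s)\in\V_p\cap\rr_{e^{sZ}D}$. By Lemma \ref{tangent}, $\im\xi(s)\subset N(e^{sZ}D)=e^{sZ}D$.

The compression of $e^{-sZ}Xe^{sZ}$ to $D$ is $s^2T^TXT+O(s^3)$. So $\ip{\xi(s)}{X}=0$ gives $\ip{\xi}{T^TXT}=0$. Polarize in $T$, using that $\xi$ and $X$ are skew. This gives $\tr(T'^TXT\xi)=0$ for all $\A$-linear maps $T,T'\colon D\to D^\perp$. Taking $T'=XT\xi$, we get $XT\xi=0$.

Every component of $\im\xi$ is nonzero, so the submodules $T(\im\xi)$ span $D^\perp$. Hence $X=0$. Thus $\Hor_D=0$ and $N(D)=W$, contradicting $N(D)=D$.
\end{proof}

Say that $d$ is \emph{admissible} if, for good $D$ of type $d$, every component of $N(D)$ has codimension at least two. In this case $N(D+S)\supset N(D)\oplus S$ for generic $S$ of type one. So $e(d+1)\geq e(d)$. We first describe the case of equality.

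\begin{lemma}\label{exchange}
Suppose $d$ is admissible and $e(d+1)=e(d)$. Then there is an analytic bundle of submodules $\Z\subset W$ over $\Omega$ such that $\Z_p\subset N(D)$ for every good $D$ of type $d$, and $N(D)=\Z_p\oplus D$ for generic $D$.
\end{lemma}
\begin{proof}
Fix $p$, and let $S,S',S'',S_0,S_1,\ldots$ be generic submodules of type one. Put $F_d(S_1,\ldots,S_d)=N(S_1+\cdots+S_d)$. For $j=d$, the hypothesis gives:
\begin{itemize}
\item[$(*)$] $F_j$ is symmetric, its value contains its arguments and has components of codimension at least two, and $F_j(S_1,\ldots,S_j)+S_0$ is symmetric in $S_0,\ldots,S_j$.
\end{itemize}
Given $F_j$ satisfying $(*)$, with $j\geq1$, we construct $F_{j-1}$.

Fix $S_2,\ldots,S_j$, write $F(S)=F_j(S,S_2,\ldots,S_j)$, and consider one component at a time. By $(*)$, $F(S)+F(S')=F(S)\oplus S'$, which is a proper subspace. In particular, $F(S)\cap F(S')$ is a hyperplane in $F(S)$. Likewise, $F(S'')$ meets $F(S)$ and $F(S')$ in hyperplanes of $F(S'')$. These two hyperplanes coincide, since otherwise the generic line $S''$ would lie in $F(S)+F(S')$.

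It follows that $F(S)\cap F(S')$ is independent of the generic pair $(S,S')$. Call it $F_{j-1}(S_2,\ldots,S_j)$. Then $F_j(S_1,\ldots,S_j)=F_{j-1}(S_2,\ldots,S_j)\oplus S_1$, and $F_{j-1}$ satisfies $(*)$.

Put $\Z_p=F_0$. Then $N(D)=\Z_p\oplus D$ for generic $D$, and $\Z_p\subset N(D)$ for all good $D$ by continuity. Finally, the components of $\Z_p$ have dimensions independent of $p$, and $\Z_p$ is the intersection of finitely many $N(D)$ with $D$ good. The same choices of $D$ then work at nearby points, so $\Z$ is analytic.
\end{proof}

The next result is the central step. Its proof is the only place, after Proposition \ref{commute}, where we use \eqref{integrable}.

\begin{proposition}\label{growth}
If $d\geq8$ is admissible and $e(d)>0$, then $e(d+1)>e(d)$.
\end{proposition}
\begin{proof}
Suppose not. Then the bundle $\Z$ of Lemma \ref{exchange} is nonzero, and its components have codimension at least $10$. Let $\tilde a$ be a local section of $\Z$, with value $a$ at $p$. Submodules and vectors at $p$ are extended by radial parallel transport, so that they are parallel at $p$.

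\emph{Step 1: there is a bundle map $C\colon\Z\to\Z$ with $\nabla_Y\tilde a\equiv YCa$ modulo $\Z$.}

Let $D$ be generic of type $d$. Let $X\in\Hor_D$, and let $Y\in\p$ commute with $X$. Extend $X$ to a section $\tilde X$ of $\Hor_D$. Then $\nabla_Y\tilde X$ annihilates $D$, and it is horizontal by Proposition \ref{commute}. So it lies in $\Hor_D$ and annihilates $a$. Differentiating $\tilde X\tilde a=0$ gives
\begin{equation}\label{Xa}
X\,\nabla_Y\tilde a=0 .
\end{equation}

Take $Y=u\wedge v$ with $(u,v)$ generic, and take $D$ generic among the submodules of type $d$ containing $u$ and $v$. Then $Y$ commutes with all of $\Hor_D$, so $\nabla_Y\tilde a\in N(D)=\Z_p+D$. Intersecting over such $D$, we find $\nabla_Y\tilde a\in\Z_p+\A u+\A v$. By Lemma \ref{linear}, there is a unique $Ca\in W_p$ with $\nabla_Y\tilde a\equiv YCa$ modulo $\Z_p$ for all $Y$. By uniqueness, $C$ is linear in $a$ and smooth in $p$.

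Next take $Y=X$ in \eqref{Xa}. We get $X^2Ca=0$, hence $XCa=0$ because $X$ is skew. So $Ca\in N(D)$ for every generic $D$, that is, $Ca\in\Z_p$.

\emph{Step 2: $C^2$ is the identity.}

Let $Y,Y'$ be parallel at $p$. Step 1 gives $\nabla_{Y'}\tilde a=Y'C\tilde a+m(Y')$ and $\nabla_Y(C\tilde a)=YC^2\tilde a+m'(Y)$, where $m$ and $m'$ take values in $\Z$. Hence
\[\nabla_Y\nabla_{Y'}\tilde a\equiv Y'YC^2a+Y'm'(Y)+YCm(Y')\pmod{\Z_p}.\]
Antisymmetrize, and compare with $R(Y,Y')a=-[Y,Y']a$. With $c=C^2a-a\in\Z_p$ and $z=m'-Cm$, we obtain
\[[Y,Y']c\equiv Y'z(Y)-Yz(Y')\pmod{\Z_p}.\]

Take $Y'=v\wedge c$ with $v$ generic in $\Z_p^\perp$, and take any $Y$ annihilating $\Z_p$. Put $x=Y'c=\lambda(c,c)v$. The left side is $Yx$, and the right side lies in $\A v$. Both are orthogonal to $\Z_p$, so $Yx\in\A v$. Now choose $Y=w\wedge x$ with $w$ generic in $(\Z_p+\A v)^\perp$. Then $Yx=\lambda(x,x)w$, so $\lambda(x,x)=0$. It follows in turn that $x=0$, $\lambda(c,c)=0$, and $c=0$.

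\emph{Step 3: the contradiction.}

By Step 2 we can choose $a\neq0$ with $Ca=\varepsilon a$, where $\varepsilon=\pm1$. Fix a generic $D$ of type $d$, and put $N=N(D)$ and $U=N^\perp$.

Let $w\in U$. Near $p$, the field $\tilde a\wedge w$ is orthogonal to $\Hor_D$. So it lies in the bundle $\V+\rr_D$, which has constant rank. Thus there is a smooth vertical field
\[\tilde\xi_w=\tilde a\wedge w+\tilde\zeta_w,\qquad\tilde\zeta_w\in\rr_D .\]
Let $\xi_w$ and $\zeta_w$ be the values at $p$. Lemma \ref{tangent} applies to $\mathcal W=\V_p+\rr_{\Z_p}$, because $\mathcal W+\rr_{D'}=\Hor_{D'}^\perp$ for all good $D'$. It shows that $\im\zeta_w\subset N$. Writing $\lambda=\lambda(a,a)$, we conclude that $\xi_wa\equiv-\lambda w$ modulo $N$.

Let $X\in\Hor_D$ and $w,w'\in U$. At $p$, the covariant derivatives of $\tilde\zeta_{w'}$ lie in $\rr_D$, which is orthogonal to $X$. Moreover, $Xw'\perp N$. Therefore
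\[b(\xi_w,\xi_{w'},X)=\ip{Xw'}{\nabla_{\xi_w}\tilde a}=\varepsilon\ip{Xw'}{\xi_wa}=-\varepsilon\ip{Xw'}{\lambda w}.\]
By \eqref{integrable}, this is symmetric in $w$ and $w'$. Since $\lambda^T=\lambda$ and $X^T=-X$, this means that $\lambda X=-X\lambda$ on $U$. Also $\lambda X=X\lambda^\chi$. So $X\beta=0$ on $U$, where $\beta=\lambda+\lambda^\chi$.

We have $\beta^\chi=\beta$, and $\beta\neq0$ because
\[\ip{\beta a}{a}=\frac2{|\Gamma|}\sum_{\chi(\gamma)=1}\ip{\gamma a}{a}^2>0 .\]
Hence $\beta$ generates $\A$ as a two-sided ideal. The submodule $\ker X$ contains $\beta U$, so it contains $U$, and $X=0$. Thus $\Hor_D=0$ and $N(D)=W$, contradicting admissibility.
\end{proof}

\begin{proposition}\label{count}
If $k<\kappa(n-9)^2/4$, then $\V_p\cap\rr_D=0$ for all $p\in\Omega$ and generic $D$ of type $8$.
\end{proposition}
\begin{proof}
By Lemma \ref{transverse}, it suffices to show that $e(8)>0$ implies $k\geq\kappa(n-9)^2/4$. Let $d_1$ be the least $d\geq8$ which is not admissible, so that $d_1\leq n-1$. By Proposition \ref{growth}, $e(d)\geq d-7$ for $8\leq d<d_1$.

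For generic $D$ of type $d$, put $f(d)=\dim\p_D-h(d)$. Then $f(0)=k$. Let $S$ be generic of type one. The quotient $\Hor_D/\Hor_{D+S}$ embeds in $\p_D/\p_{D+S}$, so $f$ is non-increasing. It also embeds in $\p_{N(D)}/\p_{N(D)+S}$. For admissible $d$, \eqref{step} therefore gives $f(d)-f(d+1)\geq\kappa e(d)$. Summing,
\[k-f(d_1)\geq\kappa\sum_{d=8}^{d_1-1}(d-7)\geq\frac\kappa2(d_1-8)^2 .\]

For $d=d_1$, some component of $N(D)$ has codimension at most one, while every component of $D$ has codimension at least $n-d_1$. By \eqref{dimp},
\[f(d_1)\geq\dim\p_D-\dim\p_{N(D)}\geq\frac\kappa2(n-d_1-1)^2 .\]
The numbers $d_1-8$ and $n-d_1-1$ add up to $n-9$. Hence $k\geq\kappa(n-9)^2/4$.
\end{proof}

\section{Killing fields and the proof of Theorem \ref{main}}\label{S:killing}

Until the end of the proof of Proposition \ref{killing}, we assume:
\begin{equation}\label{T}
\V_p\cap\rr_D=0\quad\text{for all $p\in\Omega$ and generic $D$ of type $8$.}
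\end{equation}
The same then holds when $D$ is generated by at most four generic vectors. Let $\kk'=[\p,\p]$. Its orthogonal complement in $\kk$ is the kernel of the action of $\kk$ on $\p$.

\begin{proposition}\label{inner}
For each $p\in\Omega$ and $\xi\in\V_p$ there is a unique $\eta\in\kk'$ such that $b(Y,\xi,X)=\ip{[\eta,Y]}{X}$ for all $Y\in\p$ and $X\in\Hor_p$.
\end{proposition}
\begin{proof}
Throughout, $E$ denotes $\A u+\A v$. If $[\eta,Y]\in\V_p$ for all $Y$, then for generic $(u,v)$ we have $[\eta,u\wedge v]\in\V_p\cap\rr_E=0$. So $\eta=0$. This proves uniqueness.

Define $B\colon\p\to\Hor_p$ by $\ip{B(Y)}{X}=b(Y,\xi,X)$. Every element of $\Hor_E$ commutes with $u\wedge v$. By Proposition \ref{commute},
\begin{equation}\label{BE}
B(u\wedge v)\in\V_p+\rr_E .
\end{equation}

\emph{Step 1: a formula modulo $\rr_{E_0}$.} Fix a generic pair $(u_0,v_0)$, generating a submodule $E_0$. Near this pair, the spaces $\V_p+\rr_E$ have constant dimension. So there are smooth functions $x,y$ with
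\[B(u\wedge v)\equiv x(u,v)\wedge v+u\wedge y(u,v)\pmod{\V_p}.\]
Differentiate once in $u$ and once in $v$ at $(u_0,v_0)$. We obtain $\RR$-linear maps $P_1,P_2$ such that, for \emph{all} $u,v$,
\[B(u\wedge v)\equiv P_1u\wedge v+u\wedge P_2v\pmod{\V_p+\rr_{E_0}}.\]
By skew-symmetry we may replace both $P_i$ by their mean $P$. Since $\gamma u\wedge\gamma v=\chi(\gamma)u\wedge v$, we may then replace $P$ by the average of the $\gamma^{-1}P\gamma$. Thus $P$ commutes with $\Gamma$, and
\[B(Y)\equiv P*Y+J(Y)\pmod{\V_p}\]
for a linear map $J\colon\p\to\rr_{E_0}$.

\emph{Step 2: removing $J$.} Let $Y=u\wedge v$ with $(u,v)$ generic. By \eqref{BE}, $J(Y)\in\V_p+\rr_E$. As $\V_p\cap\rr_{E_0+E}=0$, we get $J(Y)\in\rr_E$.

For arbitrary $Y$, write $J(Y)=u_0\wedge x_1(Y)+v_0\wedge x_2(Y)$. For $z\perp E_0$,
\[J(Y)z=\lambda(x_1,z)u_0+\lambda(x_2,z)v_0 .\]
Hence $x_1,x_2$ are well-defined linear maps $\p\to W/E_0$. If $Y=u\wedge v$ is generic and $z\perp E_0+E$, then $J(Y)z\in E_0\cap E=0$. So $x_i(Y)\in E_0+E$. By Lemma \ref{linear}, $x_i(Y)\equiv Yc_i$ for some $c_1,c_2\in W$.

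The map $Y\mapsto u_0\wedge Yc_1+v_0\wedge Yc_2$ equals $Y\mapsto P'*Y$, where $P'$ is the average of the $\Gamma$-conjugates of $-u_0c_1^T-v_0c_2^T$. Absorb $P'$ into $P$. Now $J(Y)$ has image in $E_0$ and annihilates $E_0^\perp$. For generic $Y=u\wedge v$ it still lies in $\rr_E$, so it maps $E^\perp$ into $E\cap E_0=0$. Since $E^\perp+E_0^\perp=W$, we conclude that $J=0$.

\emph{Step 3: removing the symmetric part.} Write $P=\eta+S$, with $\eta\in\kk$ and $S$ symmetric. Let $Y=u\wedge v$ be generic. By \eqref{T}, $\Hor_p+\p_E=\p$, so there is $X\in\Hor_p$ with $X-Y\in\p_E$. This $X$ commutes with $Y$, and $P*Y\in\rr_E$. By Proposition \ref{commute},
\[0=\ip{P*Y}{X}=\ip{P*Y}{Y}=\ip{S*Y}{Y}.\]
By continuity, $\ip{S*Y}{Y}=0$ for every $Y=u\wedge v$. If $u,v$ are eigenvectors of $S$, then $S*Y$ is a multiple of $Y$, and therefore it vanishes. Such $Y$ span $\p$. Hence $B(Y)\equiv[\eta,Y]$ modulo $\V_p$, and we may project $\eta$ to $\kk'$.
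\end{proof}

\begin{proposition}\label{killing}
Assume \eqref{T}, and that the fibers of $\sigma$ are connected. Then they are the orbits of a compact connected $k$-dimensional group of isometries.
\end{proposition}
\begin{proof}
On the bundle with fiber $\p\oplus\kk'$, consider the connection
\[\D_Y(\xi,\eta)=\big(\nabla_Y\xi-[\eta,Y],\ \nabla_Y\eta-[\xi,Y]\big).\]
It is flat, and the first components of its parallel sections are the Killing fields. Indeed, the parallel sections are $g\mapsto\operatorname{Ad}_{g^{-1}}Z$ with $Z\in\p\oplus\kk'$.

Let $\mathcal K$ be the set of pairs $(\xi,\eta)$ given by Proposition \ref{inner}. It is a smooth subbundle over $\Omega$, and it projects isomorphically onto $\V$. We claim that $\mathcal K$ is parallel.

Let $s$ be a section of $\mathcal K$. By the definition of $\eta$, the first component of $\D_Ys$ is vertical. So
\[\D_Ys=s_Y+(0,\tau(Y)),\]
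where $s_Y$ is a section of $\mathcal K$ and $\tau$ is linear in $Y$. Taking first components modulo $\V$, flatness of $\D$ gives
\[[\tau(Y),Y']-[\tau(Y'),Y]\in\V .\]
For $Y=u\wedge v$ and $Y'=u'\wedge v'$, the left side lies in $\rr_D$, where $D$ is generated by $u,v,u',v'$. By \eqref{T} it vanishes for generic choices. By bilinearity it vanishes for all $Y,Y'$.

The trilinear form $\ip{[\tau(Y),Y']}{Y''}$ is thus symmetric in $Y,Y'$ and skew in $Y',Y''$. So it is zero. Hence $\tau=0$, which proves the claim.

Consequently, on a small open set, $\V$ is spanned by Killing fields. If a factor $\RR$ was added, these fields are orthogonal to it, so in every case they are Killing fields of $M$. They annihilate the $\rho_i$ on an open set, hence everywhere by analyticity.

Let $G_\sigma$ be the identity component of the closed subgroup of $G$ that preserves each fiber. Its orbits have dimension $k$ on a nonempty open set, hence on an open dense set. An orbit of dimension $k$ is open and closed in its fiber, so it is the whole fiber.

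Now let $p,p'$ be any two points in the same fiber. Choose $p_i\to p$ on orbits of dimension $k$. Since $\sigma$ is a submetry, there are points $p_i'\to p'$ with $\sigma(p_i')=\sigma(p_i)$. Then $p_i'\in G_\sigma\cdot p_i$, and compactness gives $p'\in G_\sigma\cdot p$. So the fibers are the orbits of $G_\sigma$.

Finally, suppose a Killing field of $G_\sigma$ vanishes at a point of $\Omega$. By uniqueness in Proposition \ref{inner}, its covariant derivative vanishes there too, so the field is zero. Therefore $\dim G_\sigma=k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Either hypothesis forces $r\geq10$. So $M$ is locally one of the spaces of Section \ref{prelimsym}, and $n\geq r$. In case (a),
\[k<\frac{(r-9)^2}4\leq\frac{\kappa(n-9)^2}4 .\]
In case (b), \eqref{dimp} and $\delta\leq\kappa$ give $\dim M\leq\kappa n(n+1)/2$. Hence
\[k\leq\Big(\frac12-\frac{10}n\Big)\frac{\kappa n(n+1)}2=\frac{\kappa(n-20)(n+1)}4<\frac{\kappa(n-9)^2}4 .\]
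In both cases Proposition \ref{count} gives \eqref{T}, and Proposition \ref{killing} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The orbits of $G_\sigma$ form a singular Riemannian foliation. Since $\dim G_\sigma=k$, it is regular exactly when all isotropy groups are finite. The algebraic functions on $M$ form a finitely generated algebra \cite[Section 2]{LMR25}, on which $G_\sigma$ acts locally finitely. The basic ones are the invariants of this action, so they form a finitely generated algebra by Hilbert's theorem.
\end{proof}

\begin{example}\label{sharp}
For arbitrarily large $n$, the sphere $S^{n-1}$ carries an inhomogeneous isoparametric foliation \cite{FKM81}. Pull it back under $SO(n)\to SO(n)/SO(n-1)$. This gives a manifold submetry from $SO(n)$ with connected fibers, of dimension less than $\dim SO(n)\leq 2r^2+r$.

This submetry is not homogeneous. Otherwise its fibers would be the orbits of $G_\sigma$, which we lift to a connected subgroup of $SO(n)\times SO(n)$. The right translations in this subgroup form a normal subgroup. It contains $SO(n-1)$ and is not all of $SO(n)$, so its identity component is $SO(n-1)$. Hence the action descends to an isometric action on $S^{n-1}$, whose orbits are the leaves of the given foliation. This is a contradiction.
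\end{example}

\end{document}
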